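\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Lem}[Pro]{Lemma}
\newtheorem{Thm}[Pro]{Theorem}
\newtheorem{Cor}[Pro]{Corollary}
\newtheorem{Def}[Pro]{Definition}
\newtheorem{MThm}{Theorem}
\renewcommand{\theMThm}{\Alph{MThm}}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H^1}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\X}{\mathcal X}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\sv}{\mathcal V_{II}(S;\X)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\conv}{\operatorname{conv}}
\begin{document}

\title[Stable complete Lipschitz surfaces in $\HH$]{Stable complete Lipschitz surfaces in $\HH$ are vertical planes or entire graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

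\begin{abstract}
Danielli, Garofalo, Nhieu and Pauls showed that a stable complete embedded $C^2$ minimal surface in the Heisenberg group $\HH$ without characteristic points is a vertical plane. We classify the stable complete oriented surfaces which are only Lipschitz and immersed, with no assumption on the characteristic locus. They are the vertical planes and a family of entire graphs given by the convex solutions of the eikonal equation, and all of them minimize the perimeter. The hypothesis that the surface be locally a Lipschitz graph cannot be dropped, even at a single point.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Bernstein's theorem on entire minimal graphs has a stronger form in which no graph appears.

\begin{Thm}[\cite{dCP,FCS,Po}]
A complete oriented stable minimal surface immersed in $\R^3$ is a plane.
\end{Thm}

We study the same question in the first Heisenberg group $\HH$, with the horizontal perimeter in place of the area (see Section \ref{S:def} for the definitions). Here a surface may have characteristic points, where its tangent plane is horizontal and the integrand of the perimeter is not differentiable. For surfaces without such points the answer was found by Danielli, Garofalo, Nhieu and Pauls; intrinsic graphs had been treated in \cite{BSV}.

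\begin{Thm}[\cite{DGNP}]\label{T:DGNP}
A stable complete embedded $C^2$ minimal surface in $\HH$ with empty characteristic locus is a vertical plane.
\end{Thm}

The subject has since developed along two lines. Hurtado, Ritor\'e and Rosales, who found Theorem \ref{T:DGNP} independently for immersed surfaces, kept the smoothness and allowed characteristic points.

\begin{Thm}[\cite{HRR}]\label{T:HRR}
A complete connected oriented stable $C^2$ surface in $\HH$ is a Euclidean plane or is congruent to the paraboloid $t=xy/2$.
\end{Thm}

The second line lowers the regularity and keeps the characteristic locus empty. Galli and Ritor\'e \cite{GaR} reached the class $C^1$, Nicolussi and Serra Cassano \cite{NSC} treated entire Lipschitz intrinsic graphs, and Giovannardi and Ritor\'e proved the following, also for sub-Finsler perimeters.

\begin{Thm}[\cite{GiR}]\label{T:GiR}
A complete connected oriented stable surface in $\HH$ which is locally the intrinsic graph of a Euclidean Lipschitz function is a vertical plane.
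\end{Thm}

There are further results for entire intrinsic graphs which are Sobolev \cite{NSV}, or ruled and minimizing \cite{Y}. For the higher Heisenberg groups see \cite{BSV,GV}.

Neither line reaches the many known minimizers which have characteristic points and are not $C^2$ \cite{Pa,CHY,MSV,R,NGR}. The proof of Theorem \ref{T:HRR} uses the short list, due to Ritor\'e and Rosales \cite{RR}, of the complete stationary $C^2$ surfaces with characteristic points. No such list is available with less regularity. Moreover, the characteristic locus of a Lipschitz minimizer need not be closed, so that one cannot work separately on it and on an open regular part.

The purpose of this paper is to give the classification for all Lipschitz surfaces. We first describe the surfaces which occur.

\begin{Def}\label{D:Sf}
Let $f:\R^2\to\R$ be convex and not affine, with $|\nabla f|=1$ a.e. For a.e.\ $z=(x,y)$ put
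\[
\ell(z)=\sup\{u\ge0\mid f(z-u\nabla f(z))=f(z)-u\},\qquad a=\ell-\tfrac12\ell^2\Delta f,
\]
where $\Delta f$ is the pointwise Laplacian. We denote by $S_f$ the entire graph $t=G(z)$ defined by $G(0)=0$ and
\begin{equation}\label{Sf}
dG=\tfrac12(x\,dy-y\,dx)-a\,(f_x\,dy-f_y\,dx).
\end{equation}
\end{Def}

We shall see that $G$ exists and is locally Lipschitz. The choices $f=|z|$ and $f=|x|$ give $t=0$ and $t=-xy/2$. The support functions of the closed subsets of the unit circle give the cones of \cite{NGR}, most of which are not $C^1$.

In Section \ref{S:rul} we show that a complete stationary Lipschitz surface is a disjoint union of open horizontal segments, half-lines and lines, its \emph{rulings}, and of their endpoints. Our main technical result concerns the segments.

\begin{MThm}\label{I:unstable}
Let $S$ be a complete stationary Lipschitz surface with a bounded ruling. There is a compactly supported contact field $\X$ such that $\sv<0$. In particular $S$ is unstable.
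\end{MThm}

The next theorem, which makes no use of stability, deals with the half-lines.

\begin{MThm}\label{I:graph}
Let $S$ be a complete stationary Lipschitz surface with no bounded ruling. If some ruling is a half-line, then $S$ is a vertical translate of a graph $S_f$.
\end{MThm}

Together they lead to the classification.

\begin{MThm}[of Bernstein type]\label{I:main}
For a complete connected oriented Lipschitz surface $S$ immersed in $\HH$ the following are equivalent:
\begin{itemize}
\item[(i)] $S$ is stable;
\item[(ii)] $S$ minimizes the horizontal perimeter;
\item[(iii)] $S$ is a vertical plane or a vertical translate of a graph $S_f$.
\end{itemize}
In particular a stable $S$ is embedded, and it is a vertical plane if and only if it has no characteristic points.
\end{MThm}

Thus embeddedness, $C^2$ regularity and the condition on the characteristic locus are all removed from Theorem \ref{T:DGNP}. The last assertion gives back the conclusion of Theorem \ref{T:GiR}. Theorem \ref{T:HRR} follows from the list of the entire stationary $C^2$ graphs in \cite[Theorem 5.1]{RR}.

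The regularity hypothesis is sharp in the following sense. The surface below is the broken plane of \cite{NSC,Y}. Its stability among intrinsic graphs was proved in \cite{NSC}, and by \cite{Y} it is not a minimizer.

\begin{Pro}\label{P:broken}
The complete polyhedral surface
\[
\{t=0,\ |y|\le|x|\}\cup\{y=x,\ t\le0\}\cup\{y=-x,\ t\ge0\},
\]
which is a Lipschitz graph near each of its points except the origin, is stable under all smooth compactly supported deformations.
\end{Pro}

To prove Theorem \ref{I:unstable} we reduce stability to a Hardy inequality on the set where the rulings start. Its potential measures the rate at which bounded rulings converge. The set may branch exponentially fast, but a Gauss--Bonnet inequality for trees shows that it can grow only as much as the rulings converge. The constants in the two inequalities turn out to be incompatible.

Several ingredients have earlier sources. The quadratic polynomial attached to a ruling, and the test function for complete lines, come from \cite{DGNP}. Moving the characteristic curves is the way in which helicoids are excluded in \cite{HRR}. The combination of the Gauss--Bonnet formula with a radial test function is Pogorelov's \cite{Po}. Contact variations were studied in \cite{NG}, and convexity and duality for graphs over the $xy$-plane in \cite{CHY,MR}. The decomposition into rays is borrowed from Monge's problem \cite{EG,CFM}. Our analysis of their endpoints is related to that of the characteristic locus of $C^1$ graphs in \cite{CHMY} and of the cut locus in \cite{ST}.

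One hypothesis remains. As in Theorems \ref{T:HRR} and \ref{T:GiR}, we assume that $S$ is oriented, which is automatic if it is properly embedded. We use this to move the two ends of a bounded ruling independently. We have not been able to decide whether $\HH$ contains complete one-sided stable surfaces; $\R^3$ does not \cite{Ros}.

\section{\textbf{Definitions}}\label{S:def}

We write the points of $\HH$ as $(z,t)$, with $z=x+iy$, and we put $\ip z{z'}=\operatorname{Re}(\bar zz')$ and $z\times z'=\operatorname{Im}(\bar zz')$. The group law is
\[
(z,t)\circ(z',t')=(z+z',\,t+t'+\tfrac12z\times z').
\]
The left-invariant fields $X_1=\p_x-\frac y2\p_t$ and $X_2=\p_y+\frac x2\p_t$ span the horizontal plane, which is the kernel of
\[
\eta=dt-\tfrac12z\times dz,\qquad d\eta=-dx\wedge dy.
\]
We set $T=\p_t$. Unless otherwise stated, lengths in $\HH$ refer to the metric $|dz|^2+\eta^2$.

\begin{Def}
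A \emph{Lipschitz surface} is a connected oriented surface $S$ without boundary, with a continuous map into $\HH$ which sends a neighborhood of each point homeomorphically onto the graph of a Euclidean Lipschitz function over an open subset of some plane of $\R^3$. It is \emph{complete} if the induced length metric is complete. A point is \emph{characteristic} if $S$ has a tangent plane there and this plane is horizontal. The \emph{horizontal perimeter} is the measure $dA=|\eta\wedge dz|$ on $S$.
\end{Def}

In a complete surface closed bounded sets are compact. A function or a vector field along $S$ is called \emph{smooth} if near each point of $S$ it is the restriction of a $C^\infty$ one on $\HH$. Given a smooth compactly supported field $\X$, let $A(\la)$ be the perimeter of $S+\la\X$ over a fixed relatively compact neighborhood of the support.

\begin{Def}
$S$ is \emph{stationary} if $A(\la)\ge A(0)-o(|\la|)$ for every such $\X$. It is \emph{stable} if moreover
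\[
\sv=\lim_{\la\to0}2\la^{-2}\big(A(\la)-A(0)\big)\ge0
\]
whenever the limit exists and is finite. It \emph{minimizes} the perimeter if no compactly supported Lipschitz modification of the map $S\to\HH$ lowers the perimeter.
\end{Def}

Write $\X=\zeta_1X_1+\zeta_2X_2+\psi T$, $\zeta=\zeta_1+i\zeta_2$ and $\gamma=d\psi-\zeta\times dz$. The deformation changes $z$ into $z+\la\zeta$, and $\eta$ into $\eta+\la\gamma-\frac12\la^2\zeta\times d\zeta$. Hence $\Omega_0=\eta\wedge dz$ becomes $\Omega_0+\la\Omega_1+\la^2\Omega_2+O(\la^3)$, where
\begin{equation}\label{Om}
\Omega_1=\gamma\wedge dz+\eta\wedge d\zeta,\qquad \Omega_2=\gamma\wedge d\zeta-\tfrac12(\zeta\times d\zeta)\wedge dz.
\end{equation}
We call $\X$ a \emph{contact field} if locally $\zeta_1=X_2\psi$ and $\zeta_2=-X_1\psi$ for a smooth extension of $\psi$. Then $\gamma=\kappa\eta$ with $\kappa=T\psi$. By a partition of unity, every smooth compactly supported $\psi$ is the $T$-component of a compactly supported contact field.

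We shall use coordinates in which $S$ looks like a graph over the $xy$-plane. Given $p\in S$, make a left translation so that $p=0$. The directions in which $S$ is a Lipschitz graph near $p$ form an open set, so one of them has the form $(b,1)$ with $b\in\C$. Put
\[
h=1+b\times z,\qquad w=w_1+iw_2=z+\tfrac12(b\times z)z-tb,\qquad \vartheta=\eta/h.
\]
A computation gives $h^2=1+2\,b\times w$ and
\begin{equation}\label{chart}
dw=h\,dz-b\,\eta,\qquad \vartheta\wedge dw=\eta\wedge dz,\qquad d\vartheta=-h^{-3}dw_1\wedge dw_2.
\end{equation}
The left translations $q\mapsto(sb,s)\circ q=q+sK(q)$ preserve $w$ and $h$, and $\eta(K)=h$. The kernel of $dw$ at $0$ is spanned by $(b,1)$. Therefore $w$ is a bi-Lipschitz map of a neighborhood of $p$ in $S$ onto a disc $B$, on which $\frac12<h<2$. We call this a \emph{chart}, identify it with $B$, and always suppose that it extends to a larger disc. The chart is \emph{positive} if it preserves the orientation, and \emph{negative} otherwise. Reversing the orientation of $S$ exchanges the two kinds.

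\section{\textbf{The rulings of a stationary surface}}\label{S:rul}

From now on $S$ is a complete stationary Lipschitz surface. We begin in a positive chart. Write $\vartheta=-V\times dw$ with $V\in L^\infty(B;\C)$, and put $a=|V|$. By \eqref{chart},
\begin{equation}\label{div}
\eta\wedge dz=V\,dw_1\wedge dw_2,\qquad \operatorname{div}V=h^{-3}.
\end{equation}

\begin{Lem}\label{L:pot}
There is a $1$-Lipschitz function $f$ on $\overline B$ such that $V=a\nabla f$ a.e.\ and
\begin{equation}\label{max}
f(p)=\max_{q\in\p B}\big(f(q)-|p-q|\big).
\end{equation}
\end{Lem}

\begin{proof}[\textbf{Proof}]
For $g\in C^\infty_0(B)$ the deformation $\X=g(w)K$ changes $\vartheta$ into $\vartheta+\la\,dg$, and so $V$ into $V+\la i\nabla g$. Thus $A(\la)$ is convex, and stationarity gives $\|V+i\nabla g\|_{L^1}\ge\|V\|_{L^1}$. By the Hahn--Banach theorem there is a field of norm at most $1$ which is orthogonal to every $i\nabla g$ and whose product with $V$ is $|V|$. It is the gradient of a $1$-Lipschitz function $f$. The right-hand side $\tilde f$ of \eqref{max} is $1$-Lipschitz, $\tilde f\le f$, and $\tilde f=f$ on $\p B$. By \eqref{div},
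\[
\int_B(f-\tilde f)h^{-3}=-\int_B\big(|V|-\ip V{\nabla\tilde f}\big)\le0,
\]
so that $f=\tilde f$.
\end{proof}

A \emph{ray} is a maximal open oriented segment of $B$ along which $f$ grows with unit speed. Two segments with unit growth, one of which ends where the other begins, are collinear. So distinct rays are disjoint, every ray ends on $\p B$, and each point $p$ either lies on a ray or is the initial point of at least one. Let $\D(p)$ be the set of directions of these rays.

We recall some standard consequences of \eqref{max}, see \cite{CFM,CS}. If $e\in\D(q)$ and $q+le\in\overline B$, comparison with the value at $q+le$ gives
\begin{equation}\label{semi}
f(p)\ge f(q)+\ip e{p-q}-|p-q|^2/2l.
\end{equation}
Hence $f$ is locally semiconvex, its subdifferential is $\conv\D$, the graph of $\D$ is closed, and $\D(p)$ is the set of essential limit values of $\nabla f$ at $p$. Suppose in addition that $f(q-le)=f(q)-l$, and let $\xi\in\D(p)$ with $p+l\xi\in\overline B$. Combining \eqref{semi} with $f(p+l\xi)-f(q-le)\le|p-q+l(\xi+e)|$ we get
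\begin{equation}\label{lip}
|\xi-e|\le3|p-q|/l.
\end{equation}
Almost every point lies on a ray. Indeed, let $f$ have a second order expansion at $q$, and let $e=\nabla f(q)$. For small $l$ we have $f\le f(q)$ on the circle of center $q-le$ and radius $l$. A ray from the center meets this circle, so $f(q-le)=f(q)-l$.

Let $J$ be the set where $\D$ has more than one element. All but countably many of its points are \emph{double}, that is, $\D=\{e_1,e_2\}$; at these we put $\delta=|e_1-e_2|$. Near a double point $f=\max(f_1,f_2)$, where $f_i$ is defined by \eqref{max} with $\p B$ replaced by a small arc around the end of the ray with direction $e_i$. These arcs can be taken from a countable family. The gradient of $f_1-f_2$ is close to $e_1-e_2$, so $\{f_1=f_2\}$ is a Lipschitz graph near the point. Consequently there are countably many \emph{standard arcs}, which are Lipschitz graphs contained in $J$ with $\delta$ bounded away from zero, such that each double point is interior to one of them.

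Ambrosio and De Lellis \cite{AD} proved that a viscosity solution of $H(\nabla v)=0$ in a planar domain, with $H$ of class $C^2$ and locally uniformly convex, has its gradient in $SBV_{loc}$. This applies to $v=-f$ and $H(\xi)=|\xi|^2-1$. Thus the singular part of $D^2f$ reduces to its jump part
\begin{equation}\label{jump}
\delta\,n\otimes n\;\mathcal H^1|_J,\qquad n=(e_1-e_2)/\delta.
\end{equation}

By a \emph{bundle} we mean a family of disjoint horizontal segments of $S$,
\[
P(\sigma,u)=c(\sigma)\circ(u\,e(\sigma),0),\qquad e=\exp(i\theta),
\]
where $c$ and $\theta$ are Lipschitz on a Borel set of parameters $\sigma$. Primes denote derivatives in $u$. The function $Q=\eta(P_\sigma)$ is a polynomial in $u$ of degree at most two, and direct differentiation gives
\begin{equation}\label{Q}
\begin{gathered}
\eta=Q\,d\sigma,\qquad e\times dz=-Q'd\sigma,\qquad d\theta=-Q''d\sigma,\\
\eta\wedge dz=Qe\,d\sigma\wedge du,\qquad dx\wedge dy=Q'd\sigma\wedge du.
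\end{gathered}
\end{equation}
In a chart these segments are straight, with direction $e$ and Euclidean arclength $dv=h\,du$. By \eqref{chart} and \eqref{div}, the Jacobian $j$ of $(\sigma,v)\mapsto w$ satisfies
\begin{equation}\label{j}
j=hQ'-h'Q=h^3\p_v(Q/h),\qquad \p_vj=Q'',\qquad jV=(Q/h)\,e.
\end{equation}

\begin{Lem}
Every ray is a horizontal segment of $S$. Countably many bundles of rays cover almost all of $B$, and $a>0$ a.e.
\end{Lem}

\begin{proof}[\textbf{Proof}]
By \eqref{lip}, the direction is locally Lipschitz on the set of points at distance at least $1/N$ from the ends of their ray. Cutting with countably many transversal lines, we cover almost all of $B$ by countably many Lipschitz families of rays. Their Jacobians are affine along each ray and do not vanish identically. So a null set meets almost every ray in a null set. Since $\vartheta(\nabla f)=0$ a.e., almost every ray is a horizontal curve of $S$, and it is straight because $dw=h\,dz$ along it. The same holds for all rays by approximation. The families are therefore bundles. In \eqref{j} we have $j\not\equiv0$, hence $Q\not\equiv0$, and $V\ne0$ a.e.
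\end{proof}

It follows that $\eta\wedge dz=e\,dA$ defines a unit complex number $e$ at almost every point of $S$. In a positive chart $e=\nabla f$. In a negative chart everything above holds for the opposite orientation of $S$, so the rays, oriented by $e$, begin on $\p B$. The set $\D(p)$ consists of the essential limit values of $e$, and an open segment lies in a ray exactly when $\D$ reduces to its direction along it. Thus $\D$, $J$ and the rays do not depend on the chart.

The rays piece together into maximal oriented horizontal segments, half-lines or lines of $S$, which we call \emph{rulings}. By completeness each finite end of a ruling is a point of $S$. A point which lies on no ruling is a \emph{source} if it is in a positive chart, and a \emph{sink} if it is in a negative one. Rulings begin at sources and end at sinks. We denote the sets of sources and sinks by $\Gamma_+$ and $\Gamma_-$, and put $J_\pm=J\cap\Gamma_\pm$. A negative chart contains no source, since each of its points has an incoming ray; likewise a positive chart contains no sink. Therefore
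\begin{equation}\label{disj}
\overline{\Gamma_+}\cap\overline{\Gamma_-}=\varnothing,
\end{equation}
and every point of $\overline{\Gamma_+}$ lies in a positive chart.

From now on bundles consist of whole rulings. Those with $Q\equiv0$ cover a null set and are disregarded. An integral in $d\sigma$ is a sum over countably many disjoint bundles covering almost all of $S$. The choice of bundles is immaterial, because $|Q|\,du\,d\sigma$ is the disintegration of $dA$ along the rulings.

\begin{Pro}\label{P:rul}
\textup{(i)} On almost every ruling $Q$ has constant sign and vanishes at the finite ends. We orient $\sigma$ so that $Q>0$. Then $dA=Q\,d\sigma\wedge du$, $j>0$ in positive charts, and the ruling is bounded if and only if $Q''<0$.

\textup{(ii)} In a positive chart let $\ell(p)$ be the distance from $p$ to the initial point of its ray. Almost everywhere on a compact subset of $B$ we have $a\ge\ell/C$, and $a\le C\ell$ if the initial point is in $B$.

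\textup{(iii)} Every point of $J$ is characteristic.

\textup{(iv)} In a positive chart the absolutely continuous part of $D^2f$ is $(Q''/j)\,ie\otimes ie$.

\textup{(v)} Let $o$ be the source of a ruling which has one, and let $dm=Q'(o)\,d\sigma$ on these rulings. Let $d\mu=\delta\,ds$ on $J$, where $s$ is arclength. Then $\mu$ and $|Q''|\,du\,d\sigma$ are locally finite, and the image of $m$ under $o$ is $\mu|_{J_+}$.
\end{Pro}

\begin{proof}[\textbf{Proof}]
In a positive chart $V=ae$, so $jQ\ge0$ by \eqref{j} and $(Q/h)^2$ is nondecreasing. In a negative chart it is nonincreasing. A zero of $Q$ on the ruling would thus force $Q\equiv0$. With $Q>0$, the affine function $j$ is positive on each ray of a positive chart. For $g\in C_0^\infty(B)$, \eqref{div} and \eqref{j} give
\[
0=\int_B\ip V{\nabla g}+gh^{-3}=\iint\p_v(gQ/h)\,dv\,d\sigma=-\int g(o)\,(Q/h)(o)\,d\sigma.
\]
So $Q$ vanishes at sources, and likewise at sinks. This proves (i).

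For (ii), we have $a=Q/(hj)$ and $\p_v(Q/h)=h^{-3}j$. The function $j$ is affine and positive up to $\p B$. Hence its mean between the initial point and $p$ lies between $j(p)/2$ and $Cj(p)$.

If $p\in J_+$ and $q$ is a nearby point of a ray, we apply \eqref{lip} to two elements of $\D(p)$ and obtain $\ell(q)\le C|q-p|$. By (ii), $|\vartheta|\le C|q-p|$ a.e.\ near $p$, which implies (iii).

Statement (iv) follows from \eqref{Q}, since the approximate differential of $\nabla f$ is $ie\,d\theta$. In particular $|Q''|\,du\,d\sigma$ is locally finite. Finally
\[
\int_B\ip{\nabla f}{\nabla g}=\iint j\,\p_vg\,dv\,d\sigma=-\iint gQ''\,dv\,d\sigma-\int(gh)(o)\,dm.
\]
So the singular part of $\Delta f$ is $h$ times the image of $m$. Compare this with \eqref{jump}, noting that $d\mathcal H^1=h\,ds$ on $J$ by (iii). This proves (v).
\end{proof}

We put $k=2/L$ on a ruling of finite length $L$, and $k=0$ on the others. In the first case $Q=-\frac12Q''u(L-u)$, with $u=0$ at the source. Therefore
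\begin{equation}\label{k}
k\,dm=\max(-Q'',0)\,d\sigma.
\end{equation}
Let $u_-(p)$ and $u_+(p)$ be the suprema of the lengths of the segments, contained in the closure of a ruling, which respectively end and begin at $p$.

\begin{Lem}\label{L:usc}
\textup{(i)} The functions $u_\pm$ are upper semicontinuous.

\textup{(ii)} Let $c$ be a Lipschitz curve in a chart whose velocity is a.e.\ a real multiple of an element of $\conv\D(c)$. Near a point of a ray, the distance $d$ of $c$ from the ray satisfies $|\dot d|\le Cd\,|\dot c|$.

\textup{(iii)} A nonconstant curve, parametrized by arclength, which lies in $J_+$ for almost all times is contained in $\Gamma_+$.
\end{Lem}

\begin{proof}[\textbf{Proof}]
A limit of segments on which the local potentials $f$ grow with unit speed has the same property, which gives (i). Statement (ii) follows from \eqref{lip}. In (iii) the curve lies in $\overline{\Gamma_+}$. For almost all times it is at a double point and $f\circ c$ is differentiable, so that $\dot c\perp e_1-e_2$. Near a ray this means that $\dot c$ is parallel to $e_1+e_2$. If the curve met a ray, then by (ii) and Gronwall's lemma it would remain on it for a while. This is impossible, since rays do not meet $J$.
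\end{proof}

\section{\textbf{The second variation and a Hardy inequality on the characteristic locus}}

Given $\X$, we put
\[
\alpha=\ip e{dz},\quad \beta=e\times dz,\quad \pi_1=\ip e{d\zeta},\quad \pi_2=e\times d\zeta,\quad \zeta=(q-i\phi)e.
\]
Then $\gamma=d\psi-\phi\alpha-q\beta$ and $\zeta\times d\zeta=\phi\pi_1+q\pi_2$. Since $\Omega_0\ne0$ a.e., \eqref{Om} shows that stationarity means
\begin{equation}\label{first}
\int_S\gamma\wedge\alpha+\eta\wedge\pi_1=0\qquad\text{for all }\X.
\end{equation}
If $|\Omega_1|^2/|\Omega_0|$ is integrable, dominated convergence gives
\begin{equation}\label{second}
\sv=\int_S\frac{(\gamma\wedge\beta+\eta\wedge\pi_2)^2}{dA}+2\gamma\wedge\pi_1-(\zeta\times d\zeta)\wedge\alpha.
\end{equation}

\begin{Pro}\label{P:regular}
If $e$ is locally Lipschitz, then for Lipschitz $\psi$ and $\zeta$ with compact support the right-hand side of \eqref{second} equals
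\begin{equation}\label{regular}
\iint\frac{\big(Q\phi'+Q'(\phi-\psi')\big)^2}{Q}+Q''\phi\,(2\psi'-\phi)\ du\,d\sigma.
\end{equation}
\end{Pro}

\begin{proof}[\textbf{Proof}]
We have $\pi_1=dq+\phi\,d\theta$, $\pi_2=q\,d\theta-d\phi$, $d\alpha=d\theta\wedge\beta=0$ and $d\beta=-d\theta\wedge\alpha$. By \eqref{Q} the first terms of \eqref{second} and \eqref{regular} agree. The other two terms of \eqref{second} add up to
\[
d\big(2\psi\,dq+\phi q\,\alpha+q^2\beta\big)+2\phi\,d\psi\wedge d\theta+\phi^2d\theta\wedge\alpha,
\]
and \eqref{Q} concludes the proof.
\end{proof}

In general we use contact fields. We denote by $\psi_s$ the derivative of $\psi$ along the standard arcs. It is defined $\mu$-a.e., up to sign.

\begin{Thm}\label{T:sv}
For a compactly supported contact field $\X$ with $T$-component $\psi$,
\[
\sv=\I(\psi):=\iint\big(Q\psi''^2+Q''\psi'^2\big)\,du\,d\sigma+\int_J\psi_s^2\,d\mu.
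\]
\end{Thm}

\begin{proof}[\textbf{Proof}]
Here $\gamma=\kappa\eta$, $\phi=\psi'$ and $\Omega_1=(\kappa e+\zeta')\,dA$. So \eqref{second} applies, and its first term is $\psi''^2dA$. Differentiating $d\psi=\zeta\times dz+\kappa\eta$ we get
\[
\pi_2\wedge\alpha=\pi_1\wedge\beta+d\kappa\wedge\eta-\kappa\,\alpha\wedge\beta.
\]
It follows that
\[
2\kappa\,\eta\wedge\pi_1-(\zeta\times d\zeta)\wedge\alpha=d\psi\wedge\pi_1+\big[\kappa q\,\alpha\wedge\beta+\eta\wedge\ip e{d(\kappa\zeta)}\big].
\]
The bracket is the integrand of \eqref{first} for the horizontal field with component $\kappa\zeta$, so its integral is zero.

The function $q=\ip e\zeta$ is in $SBV_{loc}$. If $d^aq$ is the absolutely continuous part of its differential, then $\pi_1=d^aq+\psi'd\theta$. By \eqref{Q}, $\psi'd\psi\wedge d\theta=Q''\psi'^2d\sigma\wedge du$. It remains to compute $\int d\psi\wedge d^aq$.

The full differential satisfies $\int d\psi\wedge dq=0$. To see this, localize $\psi$ to the charts and mollify it; the tangential derivatives converge weakly$^*$ on each standard arc. In a positive chart orient $J$ by $-in$, with $n$ as in \eqref{jump}. Since $J$ is horizontal, $\psi_s=\zeta\times(-in)=-\ip\zeta n$. The jump of $q$ in the direction $n$ is $\delta\ip\zeta n=-\delta\psi_s$. Reversing the orientation of $S$ changes the sign of $e$ and leaves $\int d\psi\wedge dq$ unchanged, so negative charts contribute in the same way. Hence $\int d\psi\wedge d^aq=\int_J\psi_s^2\,d\mu$.
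\end{proof}

We want to minimize $\I$ on each ruling separately. Since $J$ may accumulate on the rulings, this needs an approximation lemma. Call $g$ \emph{elementary} if $g=\mathbf 1_I(\sigma)g_0(u)$ on one bundle and $g=0$ elsewhere, where $I$ is compact, $g_0\in C_0^\infty(\R)$, and a fixed neighborhood of the support of $g_0$ lies within each ruling with $\sigma\in I$. For such $g$ we set $g_s=0$.

\begin{Lem}\label{L:approx}
An elementary function is a limit of smooth compactly supported functions for the seminorm
\[
\|g\|^2=\iint\big(Qg''^2+|Q''|g'^2\big)\,du\,d\sigma+\int_Jg_s^2\,d\mu.
\]
\end{Lem}

\begin{proof}[\textbf{Proof}]
After splitting $I$ and $g_0$, we may assume that $g$ has compact support in a chart, say a positive one. Mollify it in the variable $w$:
\[
g_\eps(p)=\int_I\int gj\ \varphi_\eps\big(p-w(\sigma,v)\big)\,dv\,d\sigma.
\]
The affine function $j$ is positive on a fixed neighborhood of the support, so $|\p_v^i(gj)|\le Cj$ for $i\le2$. Let $\xi$ be an element of $\D(p)$ or, if $p$ is a double point, the direction of $e_1+e_2$. By \eqref{lip}, $|\xi-e(\sigma)|\le C\eps$ for every $\sigma$ which contributes to the integral. Write $\p_\xi=\p_{e(\sigma)}+\p_{\xi-e(\sigma)}$, and remove the derivatives $\p_{e(\sigma)}$ from the kernel by integrating by parts in $v$. We obtain
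\[
|\p_\xi g_\eps(p)|+|\p_\xi^2g_\eps(p)|\le C\eps^{-2}\iint_{|w-p|<\eps}j\,dv\,d\sigma\le C.
\]
Thus $g_\eps'$, $g_\eps''$ and $(g_\eps)_s$ are uniformly bounded. The support of $g$ is compact and disjoint from $J$, so $\mu(\operatorname{supp}g_\eps)\to0$. On almost every ruling $g_\eps\to g$ a.e., and therefore $g_\eps'$ and $g_\eps''$ converge weakly to $g'$ and $g''$. By Mazur's lemma, convex combinations of the $g_\eps$ converge to $g$ in the seminorm.
\end{proof}

\begin{Cor}\label{C:hardy}
Suppose that $\I(\psi)\ge0$ for all smooth compactly supported $\psi$. Then every Lipschitz function $\psi$ with compact support satisfies
\begin{equation}\label{hardy}
\frac12\int k^2\psi(o)^2\,dm\le\int_{J_+}\psi_s^2\,d\mu.
\end{equation}
\end{Cor}

\begin{proof}[\textbf{Proof}]
By \eqref{disj} we may assume that $\psi$ vanishes near $\overline{\Gamma_-}$. By mollification in the charts and Mazur's lemma we may also assume that it is smooth. On a ruling $r$ put $\I_r(F)=\int(QF''^2+Q''F'^2)\,du$. We claim that
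\begin{equation}\label{inf}
\inf_{g\in C_0^\infty(r)}\I_r(\psi+g)\le-\tfrac12k^2Q'(o)\psi(o)^2,
\end{equation}
where the right-hand side is zero if $r$ has no source. In that case $g=-\psi$ is admissible.

Otherwise let $u=0$ at the source. The infimum is unchanged if we allow functions $g$ which are smooth up to the finite ends, vanish there, and vanish for large $u$. Indeed, $Q$ vanishes at those ends. Cutting $g$ off at distance $\eps$ from them therefore gives a bounded family for the norm $(\int Qg''^2+g'^2)^{1/2}$, and Mazur's lemma applies again. If $r$ has finite length $L$, take $\psi+g=\psi(o)(1-u/L)$. Then
\[
\I_r(\psi+g)=Q''\psi(o)^2/L=-\tfrac12k^2Q'(o)\psi(o)^2.
\]
If $r$ is a half-line, take $\psi+g=\psi(o)\chi(u/M)$, with $\chi\in C_0^\infty(\R)$ and $\chi(0)=1$. Then $\I_r(\psi+g)=O(1/M)$. This proves \eqref{inf}.

By Lemma \ref{L:approx}, $\I(\psi+g)\ge0$ for every finite sum $g$ of elementary functions. The infimum in \eqref{inf} may be taken over a countable family of profiles $g_0$. Inner regularity of $d\sigma$ and monotone convergence then give
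\[
0\le\int_{J_+}\psi_s^2\,d\mu+\int\inf_g\I_r(\psi+g)\,d\sigma,
\]
and \eqref{hardy} follows.
\end{proof}

\section{\textbf{Proof of Theorem \ref{I:unstable}: Surfaces with a bounded ruling are unstable}}

\subsection{The helicoid}
The simplest example shows what has to be done. On the helicoid $(u\exp(i\sigma),\sigma/2)$ we have $Q=\frac12(1-u^2)$ for $|u|<1$. These segments are rulings with $k=1$, and $J_+$ is a helix on which $\delta=2$. The inequality \eqref{hardy} reads $\frac12\int\psi^2ds\le2\int\psi_s^2ds$, and it fails for a long cutoff function. This recovers the instability found in \cite{HRR}. In general $J_+$ branches, and we must estimate the cost of cutting off.

\subsection{A Gauss--Bonnet inequality for trees}
By an arc we mean a simple rectifiable curve. For a Borel set $E\subset\Gamma_+$ put
\[
\nu(E)=\int_{\{o\in E\}}k\,dm.
\]
Let $c:[0,l]\to\Gamma_+$ be an arc in a chart $B$, parametrized by arclength. Adding a ray at each end we get a crosscut, which divides $B$ into a left and a right Jordan domain. Rays contain no sources and do not cross each other. So the forward part of a ray from a point of one of these domains remains in it. Passing to the limit, we see that for $0<s<l$ the point $c(s)$ is the source of a ray in the left domain and of one in the right domain. Choose such rays, with angles $\theta_1(s),\theta_2(s)$ and ends $y_1(s),y_2(s)\in\p B$.

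Together with $c(s)$ these two rays form a \emph{chevron}, which divides $B$ in two. The \emph{front} region contains $c((s,l])$, and the \emph{back} region contains $c([0,s))$. The front region meets $\p B$ in the arc $Y(s)$ which runs counterclockwise from $y_2(s)$ to $y_1(s)$. Distinct chevrons are disjoint, so $Y(s)$ decreases with $s$. Let $\omega(s)\in(0,2\pi)$ be the angle under which $Y(s)$ is seen from $c(s)$, so that $\omega\equiv\theta_1-\theta_2$ modulo $2\pi$. At double points, hence for all but countably many $s$, it does not depend on the choices or on the chart. Reversing the arc changes $\omega$ into $2\pi-\omega$.

\begin{Lem}\label{L:arc}
\textup{(i)} The limits $\omega(0+)$ and $\omega(l-)$ exist, and $\omega(l-)-\omega(0+)\le\nu(c((0,l)))$.

\textup{(ii)} If $0<s<l$ and $c(s)$ is a double point, then every arc in $\Gamma_+$ which ends at $c(s)$ contains $c([s,s+\eps])$ or $c([s-\eps,s])$ for some $\eps>0$.
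\end{Lem}

\begin{proof}[\textbf{Proof}]
Since $Y(s)$ decreases and $c$ is Lipschitz, $\omega(s)-Cs$ is nonincreasing for some $C$. So the limits exist, and their difference is at most $\int(\dot\theta_1-\dot\theta_2)\,ds$. The functions $y_i$ are monotone, so the $\theta_i$ have bounded variation. Up to a null set of $s$, the left rays therefore form countably many bundles with $\sigma=s$. As $y_1$ moves clockwise, their Jacobian $j$ is nonnegative, and so $Q\ge0$. By \eqref{Q}, $\dot\theta_1=-Q''$, and by \eqref{k} the integral of $\dot\theta_1$ is at most the measure $k\,dm$ of the left rays. The right rays, with $\sigma=-s$, give the same bound for $-\dot\theta_2$. This proves (i).

For (ii), we may assume that the second arc lies in $B$. Apart from $c(s)$ it avoids the chevron at $s$. Suppose that it lies in the front region, the other case being symmetric, and fix a point $q\ne c(s)$ on it. As $s'\downarrow s$ the chevron at $s'$ converges to the one at $s$, because $c(s)$ has only two rays. So for $s'$ close to $s$ it separates $q$ from $c(s)$. The second arc must meet this chevron, and it can do so only at $c(s')$.
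\end{proof}

\begin{Pro}\label{P:GB}
Let $\mathcal T\subset\Gamma_+$ be a finite tree whose edges are arcs, and let $p_1,\dots,p_N$ be leaves of $\mathcal T$ which are double points. Then
\[
\sum_{i=1}^N\delta(p_i)\le2\pi+\nu(\mathcal T).
\]
\end{Pro}

\begin{proof}[\textbf{Proof}]
Subdivide the tree so that each edge lies in a chart. To each end of each edge attach the angle $\omega(0+)$ of the edge oriented away from that end. By Lemma \ref{L:arc}, the two angles of an edge add up to at least $2\pi$ minus the $\nu$-measure of its interior.

Now fix a vertex $p$, and take a chevron close to $p$ on each edge at $p$. Each of these chevrons is joined to $p$ by an arc which avoids the others, so it lies in their back regions. Their front regions are therefore disjoint. They also avoid the rays from $p$. Letting the chevrons approach $p$, we find that the angles at $p$ add up to at most $2\pi$. At the leaf $p_i$ the angle is at most that of one of the two sectors between its rays, hence at most $2\pi-\delta(p_i)$. If the tree has $E$ edges, and so $E+1$ vertices, we obtain
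\[
2\pi E-\nu(\mathcal T)\le2\pi(E+1)-\sum_i\delta(p_i).\qedhere
\]
\end{proof}

\subsection{The test function}

\begin{proof}[\textbf{Proof of Theorem \ref{I:unstable}}]
Suppose that $S$ has a bounded ruling and that the conclusion fails. By Theorem \ref{T:sv} and Corollary \ref{C:hardy}, \eqref{hardy} holds. The set where both $u_+$ and $u_-$ are finite is open by Lemma \ref{L:usc}, and it is not empty. So the bounded rulings cover a set of positive measure, and $m\{k>0\}>0$. By Proposition \ref{P:rul}(v) there is a standard arc $c_0\subset J_+$ with
\begin{equation}\label{c0}
\int_{\{o\in c_0\}}k^2\,dm>0.
\end{equation}
Fix $p_0\in c_0$.

\emph{Step 1: a distance along $J_+$.} Choose increasing closed sets $F_i\subset J_+$ with $\sum_{i\ge1}(2i+1)\mu(J_+\setminus F_i)\le1$, and put $\Lambda=1+\sum_{i\ge1}\mathbf 1_{S\setminus F_i}$. This function is lower semicontinuous, it is infinite outside $J_+$, and
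\[
\int_{J_+}(\Lambda^2-1)\,d\mu\le1.
\]
Let $\rho(p)\in[0,\infty]$ be the infimum of $\int_c\Lambda\,ds$ over the curves $c$ from $p_0$ to $p$. Since $\delta$ is bounded below on $c_0$, $\rho$ is bounded on $c_0$.

Take bounded continuous functions $1\le\Lambda_n\uparrow\Lambda$, and define $\rho_n$ in the same way. Each $\rho_n$ is Lipschitz and proper, and $|(\rho_n)_s|\le\Lambda$. By completeness, Ascoli's theorem and monotone convergence, $\rho_n\uparrow\rho$, and $\rho(p)$ is attained whenever it is finite. The minimizing curves are arcs, they lie in $\Gamma_+$ by Lemma \ref{L:usc}(iii), and $d\rho=\Lambda\,ds\ge ds$ along them.

\emph{Step 2: growth.} We claim that for every Borel function $g\ge0$ on $[0,\infty)$,
\begin{equation}\label{growth}
\int_{J_+\cap\{\rho<\infty\}}g(\rho)\,d\mu\le\int_0^\infty g(r)\big(2\pi+\nu(\Gamma_+\cap\{\rho\le r\})\big)\,dr.
\end{equation}
By Lemma \ref{L:arc}(ii), each double point of $J_+$ with $0<\rho<\infty$ is an end of a subarc of a standard arc which is also part of a minimizing curve. A union of nondegenerate intervals is the union of countably many of them. So countably many pieces of minimizing curves cover $\mu$-almost all of $J_+\cap\{\rho<\infty\}$. We make them disjoint and use $\rho$ as the variable on each. It then suffices to show that
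\[
\sum_{i=1}^N\delta(p_i)\le2\pi+\nu(\Gamma_+\cap\{\rho\le r\})
\]
for distinct double points $p_i$ with $\rho(p_i)=r>0$. Start with a minimizing curve to $p_1$. For each further $i$, add the part of a minimizing curve to $p_i$ which follows its last point in the set already built. This gives a finite tree in $\Gamma_+\cap\{\rho\le r\}$. The $p_i$ are leaves, because $\rho<r$ at all its other points. Proposition \ref{P:GB} now gives the claim.

\emph{Step 3: conclusion.} For $R>0$ let $\Psi(r)=\max(1-r/R,0)^2$, and put
\[
E_R=\int_{J_+}\dot\Psi(\rho)^2\,d\mu,\qquad M_R=\int k^2\Psi(\rho(o))^2\,dm.
\]
The first integral is finite, since $\{\rho\le R\}$ is bounded. Apply \eqref{hardy} to $\Psi(\rho_n)$ and let $n\to\infty$. As $\dot\Psi^2\le4/R^2$, we get
\begin{equation}\label{ME}
M_R\le2\int_{J_+}\Lambda^2\dot\Psi(\rho)^2\,d\mu\le2E_R+8/R^2.
\end{equation}
The function $W=\Psi|\dot\Psi|$ satisfies $W(0)=2/R$ and $-\dot W=\frac32\dot\Psi^2$. We use \eqref{growth} with $g=-\dot W$, then Fubini's theorem, the Cauchy--Schwarz inequality and Proposition \ref{P:rul}(v):
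\[
\frac32E_R\le\frac{4\pi}R+\int W(\rho(o))\,k\,dm\le\frac{4\pi}R+\sqrt{E_RM_R}\le\frac{4\pi}R+\sqrt2\Big(E_R+\frac2{R^2}\Big).
\]
Since $\frac32>\sqrt2$, it follows that $E_R\to0$ as $R\to\infty$. By \eqref{ME}, $M_R\to0$. But $\Psi(\rho)\to1$ uniformly on $c_0$, and this contradicts \eqref{c0}.
\end{proof}

\section{\textbf{Proof of Theorem \ref{I:graph}: Surfaces ruled by half-lines are entire graphs}}

\begin{proof}[\textbf{Proof of Theorem \ref{I:graph}}]
After reversing the orientation, we may assume that there is a source. The set $U=\{u_-<\infty\}$ is open and not empty. Its open subset where $u_+<\infty$ meets no ruling, so it is empty. Thus $U$ consists of the sources and of the half-lines which begin at them.

On almost every one of these half-lines $Q(o)=0$ and $Q''\ge0$, so that $Q\le u_-Q'$. By \eqref{Q}, $dA\le u_-\,dx\wedge dy$ on $U$. Since $u_-$ is locally bounded, the $T$-component of the unit normal is locally bounded below by a positive constant. In a chart, write $S$ as the zero set of the Lipschitz function which measures displacement along $K$. The flow of $K$ consists of isometries which preserve $T$, so the $t$-derivative of this function has constant sign and is bounded away from zero. Hence $U$ is locally a Lipschitz graph over the $xy$-plane, on which
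\begin{equation}\label{slope}
|\eta|\le u_-|dz|.
\end{equation}
We give $U$ the flat metric $|dz|^2$, and use the charts with $b=0$ and $w=z$. By \eqref{jump} and Proposition \ref{P:rul}(iv), the local potentials $f$ are convex. They define a closed form $df$ on $U$.

Consider the gradient flow $\dot c\in-\conv\D(c)$. By the theory for convex functions \cite{Br}, its trajectories exist locally and are unique. Their speed $\varsigma$ is the least norm of an element of $\conv\D$ and is nonincreasing. The potential decreases at the rate $\varsigma^2$, and the flow does not increase the flat length of curves.

A trajectory first runs backwards along a ruling, with unit speed, to its source. After that $\varsigma<1$, since otherwise a ray would end at the source. So it continues in $J_+$, and it is horizontal by Proposition \ref{P:rul}(iii). If it ceased to exist at a finite time, it would converge by completeness to a point of $\overline{\Gamma_+}$ at which $\conv\D$ contains a vector of norm less than $1$. Such a point is in $J_+\subset U$. Hence the flow is defined for all positive times, and $J_+\neq\varnothing$.

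Fix $p_0\in J_+$, with speed $\varsigma_0<1$, and let $U_0$ be its component in $U$. Let $p$ be joined to $p_0$ by a curve in $U_0$ of flat length at most $l$. Integrate $df$ around the loop formed by this curve, its image under the flow at time $\tau$, and the trajectories of its ends. The speed $\varsigma_p$ of the trajectory from $p$ then satisfies
\[
\int_0^\tau\varsigma_p^2\le\varsigma_0^2\tau+2l.
\]
For $\tau_0=4l/(1-\varsigma_0^2)$ it follows that
\begin{equation}\label{slow}
\varsigma_p(\tau_0)^2\le\tfrac12(1+\varsigma_0^2)<1,\qquad\text{and so}\qquad u_-(p)\le\tau_0.
\end{equation}

We can now show that $U_0$ is complete in the flat metric. A curve from $p_0$ of finite flat length $l$ has finite length in $S$, by \eqref{slope} and \eqref{slow}. So it converges to a point $p\in S$, and $u_+(p)=\infty$ by upper semicontinuity. Suppose that also $u_-(p)=\infty$, so that $p$ lies on a ruling which is a whole line. By Lemma \ref{L:usc}(ii) and Gronwall's lemma, the trajectories which start close to $p$ remain close to this line up to time $\tau_0$. By \eqref{lip} their speed is then close to $1$, against \eqref{slow}. Hence $p\in U$.

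The local isometry $z:U_0\to\C$ is therefore bijective, and $U_0$ is an entire graph. It is then closed in $S$, so $S=U_0$. The potential $f$ is convex on $\C$, and it is not affine because $J_+\ne\varnothing$. Finally \eqref{Q} gives $\eta=-(Q/Q')\,\nabla f\times dz$. Since $Q$ vanishes at distance $\ell=u_-$ behind the point and $Q''/Q'=\Delta f$, we have $Q/Q'=\ell-\frac12\ell^2\Delta f$. This is \eqref{Sf}.
\end{proof}

It remains to put the pieces together.

\begin{proof}[\textbf{Proof of Theorem \ref{I:main}}]
Clearly (ii) implies (i). Suppose that $S$ is stable. By Theorems \ref{I:unstable} and \ref{I:graph}, either $S$ is a vertical translate of some $S_f$, or all its rulings are lines.

In the second case $e$ is locally Lipschitz by \eqref{lip}, and $a$ is locally bounded below by Proposition \ref{P:rul}(ii). So \eqref{second} holds for all smooth fields, and by mollification its right-hand side is nonnegative for Lipschitz fields as well. The rulings are the orbits of a locally Lipschitz vector field. In a flow box around a compact piece of a ruling we may therefore take $\psi=0$ and $\zeta=-i\phi e$, with $\phi$ the product of a function of $\sigma$ and a function of $u$. By Proposition \ref{P:regular}, on almost every ruling
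\[
\int_\R\frac{\big((Q\phi)'\big)^2}{Q}-Q''\phi^2\ du\ge0\qquad\text{for all }\phi\in C_0^\infty(\R).
\]
As in \cite{DGNP} we choose $\phi=\chi Q^{-1/2}$. After an integration by parts this becomes
\[
\int_\R\chi'^2\,du\ge\frac34\int_\R\frac{2QQ''-Q'^2}{Q^2}\,\chi^2\,du.
\]
If the positive polynomial $Q$ is not constant, then $2QQ''-Q'^2$ is a positive constant, and the inequality fails for a long cutoff function $\chi$. So $Q$ is constant on almost every ruling. By \eqref{Q}, $e$ and $e\times z$ are constant. Thus $S$ is locally isometric to a vertical plane which contains its image, and by completeness it is that plane. This proves that (i) implies (iii).

Next let $f$ be as in Definition \ref{D:Sf}. By convexity, $f$ grows with unit speed along the half-line in the direction of $\nabla f$ from any point of differentiability. By approximation there is such a half-line from every point. So \eqref{max} holds on each disc, and the plane decomposes into Lipschitz families of rays as in Section \ref{S:rul}. The function $\ell$ is locally bounded. Otherwise $f$ would grow with unit speed along a whole line, and a convex $1$-Lipschitz function with this property is affine.

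By \eqref{lip} the affine Jacobian $j$ does not vanish on a ray, so we may take it positive, and $\p_vj/j=\Delta f\ge0$. With $v=0$ at the initial point we have
\[
a=\frac1{j(\ell)}\int_0^\ell j\,dv\in(0,\ell].
\]
Integration by parts along the rays gives $\operatorname{div}(a\nabla f)=1$. So the right-hand side of \eqref{Sf} is closed and locally bounded, and $G$ exists and is locally Lipschitz.

On $S_f$ we have $\eta\wedge df=dA$. If $f_\eps$ is a mollification of $f$, the form $\eta\wedge df_\eps$ is closed in $\HH$, and $|\eta\wedge df_\eps|\le|\eta\wedge dz|$ on any surface. Applying Stokes' theorem and letting $\eps\to0$, we see that $S_f$ minimizes the perimeter. The same argument with a linear $f$ applies to vertical planes. So (iii) implies (ii).

Finally, the proof of Theorem \ref{I:graph} shows that $J\ne\varnothing$ in the non-vertical case, and the points of $J$ are characteristic.
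\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{P:broken}}]
Parametrize the surface by $(u\exp(i\theta(\sigma)),t(\sigma))$, where $(\theta,t)$ runs with unit speed along the broken line with vertices $(\frac\pi4,-\infty)$, $(\frac\pi4,0)$, $(-\frac\pi4,0)$, $(-\frac\pi4,\infty)$. Then \eqref{Q} holds, with $Q=1$ on the two half-planes and $Q=u^2/2$ on the plane $t=0$. Moreover $e$ is Lipschitz in $(\sigma,u)$, and $\alpha=du$. The integrand of \eqref{first} is $d\psi\wedge du+(Qq)'d\sigma\wedge du$, so the surface is stationary.

Where $Q=u^2/2$ we have $\Omega_1=O(|u|)\,d\sigma\wedge du$. Hence \eqref{second} applies to every smooth field, and the computation in Proposition \ref{P:regular} gives \eqref{regular}. For $Q=1$ the integrand there is $\phi'^2$. For $Q=u^2/2$, write $\psi=\psi(0)+u\chi$ and $F=\phi-2\chi$ on each line. The integrand becomes
\[
\tfrac12u^2F'^2+\big(uF^2+2uF\chi+2u\chi^2\big)'.
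\]
Since $F$ and $\chi$ are $O(1/|u|)$ at infinity, the second term integrates to zero. So the second variation is nonnegative.
\end{proof}

\begin{thebibliography}{CHMY}

\bibitem[AD]{AD} L. Ambrosio and C. De Lellis, \emph{A note on admissible solutions of 1D scalar conservation laws and 2D Hamilton--Jacobi equations}, J. Hyperbolic Differ. Equ. \textbf{1} (2004), 813--826.

\bibitem[BSV]{BSV} V. Barone Adesi, F. Serra Cassano and D. Vittone, \emph{The Bernstein problem for intrinsic graphs in Heisenberg groups and calibrations}, arXiv:math/0608092.

\bibitem[Br]{Br} H. Br\'ezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.

\bibitem[CFM]{CFM} L. Caffarelli, M. Feldman and R. McCann, \emph{Constructing optimal maps for Monge's transport problem as a limit of strictly convex costs}, J. Amer. Math. Soc. \textbf{15} (2002), 1--26.

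\bibitem[CS]{CS} P. Cannarsa and C. Sinestrari, \emph{Semiconcave functions, Hamilton--Jacobi equations, and optimal control}, Birkh\"auser, 2004.

\bibitem[CHMY]{CHMY} J.-H. Cheng, J.-F. Hwang, A. Malchiodi and P. Yang, \emph{A Codazzi-like equation and the singular set for $C^1$ smooth surfaces in the Heisenberg group}, J. Reine Angew. Math. \textbf{671} (2012), 131--198.

\bibitem[CHY]{CHY} J.-H. Cheng, J.-F. Hwang and P. Yang, \emph{Existence and uniqueness for $p$-area minimizers in the Heisenberg group}, arXiv:math/0601208.

\bibitem[DGNP]{DGNP} D. Danielli, N. Garofalo, D. M. Nhieu and S. D. Pauls, \emph{Stable complete embedded minimal surfaces in $\HH$ with empty characteristic locus are vertical planes}, arXiv:0903.4296.

\bibitem[dCP]{dCP} M. do Carmo and C. K. Peng, \emph{Stable complete minimal surfaces in $\R^3$ are planes}, Bull. Amer. Math. Soc. \textbf{1} (1979), 903--906.

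\bibitem[EG]{EG} L. C. Evans and W. G. Gangbo, \emph{Differential equations methods for the Monge--Kantorovich mass transfer problem}, Mem. Amer. Math. Soc. \textbf{137} (1999), no. 653.

\bibitem[FCS]{FCS} D. Fischer-Colbrie and R. Schoen, \emph{The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. \textbf{33} (1980), 199--211.

\bibitem[GaR]{GaR} M. Galli and M. Ritor\'e, \emph{Area-stationary and stable surfaces of class $C^1$ in the sub-Riemannian Heisenberg group $\HH$}, arXiv:1410.3619.

\bibitem[GiR]{GiR} G. Giovannardi and M. Ritor\'e, \emph{The Bernstein problem for $(X,Y)$-Lipschitz surfaces in three-dimensional sub-Finsler Heisenberg groups}, arXiv:2105.02179.

\bibitem[GV]{GV} G. Giovannardi and S. Verzellesi, \emph{The Bernstein problem in higher dimensional Heisenberg groups}, arXiv:2610.13913.

\bibitem[HRR]{HRR} A. Hurtado, M. Ritor\'e and C. Rosales, \emph{The classification of complete stable area-stationary surfaces in the Heisenberg group $\HH$}, arXiv:0810.5249.

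\bibitem[MSV]{MSV} R. Monti, F. Serra Cassano and D. Vittone, \emph{A negative answer to the Bernstein problem for intrinsic graphs in the Heisenberg group}, Boll. Unione Mat. Ital. (9) \textbf{1} (2008), 709--727.

\bibitem[MR]{MR} A. Moradifam and A. Rowell, \emph{Existence and structure of $P$-area minimizing surfaces in the Heisenberg group}, arXiv:2104.08624.

\bibitem[NSC]{NSC} S. Nicolussi and F. Serra Cassano, \emph{The Bernstein problem for Lipschitz intrinsic graphs in the Heisenberg group}, arXiv:1809.04586.

\bibitem[NG]{NG} S. Nicolussi Golo, \emph{Some remarks on contact variations in the first Heisenberg group}, Ann. Acad. Sci. Fenn. Math. \textbf{43} (2018), 311--335.

\bibitem[NGR]{NGR} S. Nicolussi Golo and M. Ritor\'e, \emph{Area-minimizing cones in the Heisenberg group $\HH$}, arXiv:2008.04027.

\bibitem[NSV]{NSV} S. Nicolussi Golo, F. Serra Cassano and M. Vedovato, \emph{The Bernstein problem for Sobolev intrinsic graphs in the Heisenberg group}, arXiv:2508.13717.

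\bibitem[Pa]{Pa} S. D. Pauls, \emph{$H$-minimal graphs of low regularity in $\HH$}, Comment. Math. Helv. \textbf{81} (2006), 337--381.

\bibitem[Po]{Po} A. V. Pogorelov, \emph{On the stability of minimal surfaces}, Soviet Math. Dokl. \textbf{24} (1981), 274--276.

\bibitem[R]{R} M. Ritor\'e, \emph{Examples of area-minimizing surfaces in the subriemannian Heisenberg group $\HH$ with low regularity}, arXiv:0803.1314.

\bibitem[RR]{RR} M. Ritor\'e and C. Rosales, \emph{Area-stationary surfaces in the Heisenberg group $\HH$}, arXiv:math/0512547.

\bibitem[Ros]{Ros} A. Ros, \emph{One-sided complete stable minimal surfaces}, J. Differential Geom. \textbf{74} (2006), 69--92.

\bibitem[ST]{ST} K. Shiohama and M. Tanaka, \emph{Cut loci and distance spheres on Alexandrov surfaces}, S\'emin. Congr. \textbf{1}, Soc. Math. France, 1996, 531--559.

\bibitem[Y]{Y} R. Young, \emph{Area-minimizing ruled graphs and the Bernstein problem in the Heisenberg group}, arXiv:2105.08890.

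\end{thebibliography}

\end{document}
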